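\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=31mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\QOT}{\mathrm{QOT}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

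\begin{document}
\title{Root-$n$ Inference for Optimal Transport in Every Dimension\\
via Quadratic Regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quadratically regularized optimal transport (QOT) can be estimated from samples at the parametric rate in any dimension. What is estimated, however, is the regularized problem. Its distance to optimal transport (OT) vanishes only with the regularization, and balancing this bias against the sampling error brings back the curse of dimensionality.

We show that for smooth problems the bias can be removed without increasing the asymptotic variance. An explicit linear combination of empirical QOT solutions satisfies central limit theorems for the potentials, the cost and the coupling, at rate $\sqrt n$ and centered at the \emph{unregularized population} values, in every dimension. The cost function is general, the supports are unknown and may have a boundary, and the estimator is computed from the cost matrix. For the cost and the coupling, a multilevel version has the same limits and reads only $n^{1+\beta}$ entries of that matrix, for any $\beta>0$. The analytic core is an asymptotic expansion of QOT to all orders, including the boundary layer. If the supports have a boundary, we first add small independent noise to the entries of the cost matrix, which smooths the kink of the dual problem.
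\end{abstract}

\section{Introduction}

Given probability measures $P,Q$ on compact spaces $\X,\Y$ and a continuous cost $c$, the optimal transport problem is
\begin{equation}\tag{OT}
\OT:=\min_{\pi\in\Pi(P,Q)}\int c\,d\pi ,
\end{equation}
where $\Pi(P,Q)$ is the set of couplings. In statistics, $P$ and $Q$ are observed through samples of size $n$. For smooth costs in dimension $d\ge5$, inserting the empirical measures produces an error of order $n^{-2/d}$, and for general marginals no estimator does substantially better \cite{MNW}. This error is mostly bias. The empirical cost obeys a central limit theorem around its own mean \cite{dBL}, but that mean can be replaced by $\OT$ only in special situations such as low dimension; see the survey \cite{survey}. Likewise, the empirical Brenier potential has a root-$n$ limit for $d\le3$ and cannot have one for $d\ge5$ \cite{GMS}.

Regularization is the usual remedy. The quadratically regularized problem
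\begin{equation}\tag{QOT}\label{QOT}
\min_{\pi\in\Pi(P,Q)}\int c\,d\pi+\frac\eps2\Big\|\frac{d\pi}{d(P\otimes Q)}\Big\|_{L^2(P\otimes Q)}^2
\end{equation}
has sparse solutions, concentrated within distance of order $\ell=\eps^{1/(d+2)}$ of the graph of the optimal map \cite{GN1}. For fixed $\eps$, Gonz\'alez-Sanz, del Barrio and Nutz \cite{source} proved central limit theorems for its potentials, costs and couplings in every dimension, and \cite{GNS} quantifies how the sampling error depends on $\eps$. These results give inference for the regularized quantities. They do not give inference for OT. The two costs differ by a term of order $\ell^2$, so root-$n$ accuracy would require $\ell\ll n^{-1/4}$, which for $d\ge4$ is below the spacing of the sample points.

In the entropic setting, Chizat et al.\ \cite{Chizat} proposed to cancel the leading bias by a step of Richardson extrapolation. This improves the rate, but the exponent still tends to zero as $d$ grows. Reaching $n^{-1/2}$ by extrapolation requires an expansion of the regularized problem to an order that grows with $d$. The first terms of such expansions are studied in \cite{CT,GGM,CGN}. For QOT, \cite{GN2} describes the leading behavior near the boundary of the supports by half-space profiles.

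Smoothness is known to help estimators of other kinds. For the quadratic cost, nearly parametric rates are attained by wavelet sieves for the map \cite{HR} and by kernel sums of squares for the cost \cite{Vacher}. Transport between smooth density estimates on a known domain gives an efficient estimator of the cost \cite{MBNW}; see also \cite{Kono} on limit theorems for transport functionals. These methods work in a function space adapted to the domain, or solve a continuous transport problem.

The present work shows that QOT alone suffices. We first expand its potentials, cost and coupling to all orders in $\ell$, uniformly up to the boundary (Theorem~\ref{th:exp}). We then prove that extrapolated empirical QOT satisfies three central limit theorems of the type in \cite{source}, now centered at the unregularized population quantities (Theorems~\ref{th:pot}--\ref{th:plan}). Finally, we obtain confidence intervals from subproblems of almost linear total size (Theorem~\ref{th:fast}). To our knowledge, this is the first complete expansion of a regularized transport problem with boundary. We also know of no earlier root-$n$ limit theory for OT that covers all dimensions, general costs and unknown supports.

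Two ingredients make this possible. One is a matched asymptotic expansion, in the spirit of the classical boundary layer analysis of transport processes \cite{BLP}. The sum of the two potentials solves a local equation, their difference solves the linearized Monge--Amp\`ere equation, and a random walk on a half-line supplies the Neumann data that link the layer to the interior. The other is \emph{dithering}: in the presence of a boundary we add independent noise of size $\ell^2$ to each entry of the cost matrix. The empirical problem is still an ordinary QOT problem, but its population counterpart has a smooth dual. Smoothing an optimization problem by noise is a familiar device; see, e.g., \cite{Berthet}.

Section~\ref{se:setup} fixes the setting. Section~\ref{se:main} states the theorems and outlines the proofs. Section~\ref{se:layer} analyzes the boundary layer, Section~\ref{se:exp} proves the expansion, and Section~\ref{se:clt} proves the statistical results.

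\section{Setup and Background}\label{se:setup}

We write $Pf=\int f\,dP$ and $(f\oplus g)(x,y)=f(x)+g(y)$. Smooth means $\mathcal C^\infty$ up to the boundary. Constants, including those implied by $O(\cdot)$ and $\lesssim$, never depend on $n$ or $\ell$.

\subsection{Population setting}

\begin{assumption}\label{as:main}
The spaces $\X,\Y$ are compact connected smooth manifolds of dimension $d\ge1$, possibly with boundary. The measures $P,Q$ have smooth positive densities and $c$ is continuous. There are a diffeomorphism $T:\X\to\Y$ with $T_\#P=Q$ and smooth functions $f_0,g_0$ such that
\[
D(x,y):=c(x,T(y))-f_0(x)-g_0(T(y)),\qquad x,y\in\X,
\]
vanishes on the diagonal, is smooth near it and is positive off it. For every $x$, the Hessian of $D(x,\cdot)$ at $x$ is positive definite.
\end{assumption}

In other words, the optimal map $T$ is smooth and nondegenerate, and $\OT=Pf_0+Qg_0$. This holds for all smooth positive densities when $c=\frac12\|x-y\|^2$ on smooth uniformly convex bodies \cite{Caffarelli,Urbas}, and when $c$ is the squared distance on a flat torus or a sphere \cite{Cordero,Loeper}.

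The Hessians of $D$ define a Riemannian metric on $\X$. For the quadratic cost and $T=\nabla u$, it is $\nabla^2u$. The symbols $\langle\cdot,\cdot\rangle$, $|\cdot|$, $\nabla$, $\operatorname{div}$ and $\dist$ refer to this metric, and $\rho$ is the density of $P$ with respect to its volume.

\begin{assumption}\label{as:U}
The random variable $U$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $U$ has a smooth density on $\R$ with support $[0,1]$.
\item[(b)] $U=0$ and $\partial\X=\emptyset$.
\end{enumerate}
\end{assumption}

Both assumptions are in force throughout. For $\ell>0$ and $\eps=\ell^{d+2}$, let
\begin{equation}\label{eq:primal}
\QOT_\ell:=\min_{p}\ \EE\int\Big((c+\ell^2U)\,p+\frac\eps2\,p^2\Big)\,d(P\otimes Q),
\end{equation}
where $p=p(x,y,U)\ge0$ is such that $\EE p$ is the density of a coupling. The optimal coupling is denoted by $\pi_\ell$. In case (b) this is exactly \eqref{QOT}. We call $(f,g)$ \emph{potentials} if
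\begin{equation}\label{eq:density}
p=\eps^{-1}(f\oplus g-c-\ell^2U)_+
\end{equation}
satisfies the marginal constraints at every point. In that case $p$ is the unique minimizer, and
\begin{equation}\label{eq:dual}
\QOT_\ell=Pf+Qg-\frac1{2\eps}\,\EE\int(f\oplus g-c-\ell^2U)_+^2\,d(P\otimes Q).
\end{equation}
Indeed, $\frac\eps2p^2-sp\ge-s_+^2/(2\eps)$ for $p\ge0$, with equality only at $p=s_+/\eps$.

Near $\partial\X$ we use geodesic collar coordinates $x=(x',r)$, where $r=\dist(x,\partial\X)$. We fix a smooth cutoff $\chi(r)$ that is supported in the collar and equals one near $r=0$. A \emph{layer function} is a smooth function $u$ on $\partial\X\times[0,\infty)$ such that $u(x',t)$ and all its derivatives are $O(e^{-\lambda t})$ for some $\lambda>0$. We set
\[
[u]_\ell(x)=\chi(r)\,u(x',r/\ell).
\]
A family $v_\ell:\X\to\R$ has a \emph{two-scale expansion} if there are smooth functions $v_j^o$ and layer functions $v_j^b$ such that, for every $N$,
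\[
v_\ell=\sum_{j<N}\ell^j\big(v_j^o+[v_j^b]_\ell\big)+O(\ell^N)\quad\text{uniformly on }\X.
\]
We speak of the outer part and the layer part. The coefficients are unique, as one sees by evaluating first at interior points and then at $r=\ell t$. The integral $Pv_\ell$ has an expansion in powers of $\ell$, to which $\ell^j[v^b_j]_\ell$ contributes from order $\ell^{j+1}$ on.

\subsection{Empirical setting}

Let $X_1,\dots,X_n\sim P$, $Y_1,\dots,Y_n\sim Q$ and copies $U_{ij}$ of $U$ be independent, and let $P_n,Q_n$ be the empirical measures. Consider \eqref{QOT} with marginals $P_n,Q_n$, parameter $\eps=\ell^{d+2}$ and cost matrix $c(X_i,Y_j)+\ell^2U_{ij}$. Its value is denoted by $\QOT_{n,\ell}$, its solution by $\pi_{n,\ell}$, and a measurable choice of its potentials by $(f_{n,\ell},g_{n,\ell})$. The analogues of \eqref{eq:density} and \eqref{eq:dual} hold. If $\Y$ is embedded in a Euclidean space, $T_{n,\ell}(X_i)$ is the conditional mean of the second coordinate under $\pi_{n,\ell}$ given $X_i$.

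Fix $\gamma>0$ and an integer $M$ with
\begin{equation}\label{eq:tuning}
\gamma\le\frac1{36d},\qquad M\gamma>\frac12 .
\end{equation}
For any of the above quantities $Z_{n,\ell}$, its \emph{extrapolation} is
\begin{equation}\label{eq:rich}
\widehat Z_n:=\sum_{m=1}^M(-1)^{m-1}\binom Mm Z_{n,m\ell},\qquad \ell=n^{-\gamma}.
\end{equation}
The weights sum to one and annihilate $m\mapsto m^j$ for $1\le j<M$.

\section{The main theorems}\label{se:main}

We start with the population problem.

\begin{theorem}[Complete expansion]\label{th:exp}
For small $\ell$ there is a unique pair of potentials with $P(f_\ell-f_0)=Q(g_\ell-g_0)$. The functions $\ell^{-2}(f_\ell-f_0)$ and $\ell^{-2}(g_\ell-g_0)\circ T$ have two-scale expansions. There are constants $c_j$ and $c_j(\eta)$ such that, for every $N$ and every smooth $\eta:\X\times\Y\to\R$,
\begin{align*}
\QOT_\ell&=\OT+\sum_{2\le j<N}c_j\ell^j+O(\ell^N),\\
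\int\eta\,d\pi_\ell&=\int\eta(x,T(x))\,dP(x)+\sum_{1\le j<N}c_j(\eta)\ell^j+O(\ell^N).
\end{align*}
If $\partial\X=\emptyset$, only even powers of $\ell$ occur.
\end{theorem}

The limit laws involve the linearized Monge--Amp\`ere operator $L=-\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$. Given smooth $\eta:\X\times\Y\to\R$ and smooth $h:\X\to\R$ with $Ph=0$, let $v_\eta(x)=\nabla_x\eta(x,y)|_{y=T(x)}$. Let $a_{\eta,h}$ be the solution, unique up to a constant, of the Neumann problem
\begin{equation}\label{eq:LMA}
\int\langle\nabla a,\nabla\zeta\rangle\,dP=\int\big(\langle v_\eta,\nabla\zeta\rangle+h\zeta\big)\,dP\qquad\text{for all smooth }\zeta .
\end{equation}

\begin{theorem}[CLT for potentials]\label{th:pot}
For every smooth $h$ with $Ph=0$,
\[
\sqrt n\int(h-P_nh)(\widehat f_n-f_0)\,dP_n\xrightarrow{w}N\big(0,\,2\Var_P(a_{0,h})\big).
\]
Moreover, for every compact subset $\mathcal K$ of the interior of $\X$,
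\[
\inf_{t\in\R}\max_{X_i\in\mathcal K}|\widehat f_n(X_i)-f_0(X_i)-t|=O_\PP\big(n^{-1/2+9d\gamma}\big).
\]
If $\Y$ is smoothly embedded in a Euclidean space, the same bound holds for $\max_{X_i\in\mathcal K}\|\widehat T_n(X_i)-T(X_i)\|$.
\end{theorem}

Since $\gamma$ may be arbitrarily small, the last two rates are arbitrarily close to parametric.

\begin{theorem}[CLT for costs]\label{th:cost}
We have
\[
\sqrt n\,\big(\widehat{\QOT}_n-\OT\big)\xrightarrow{w}N\big(0,\,\Var_P(f_0)+\Var_Q(g_0)\big).
\]
\end{theorem}

For the quadratic cost, this variance is the efficiency bound identified in \cite{MBNW}.

\begin{theorem}[CLT for couplings]\label{th:plan}
Let $\eta:\X\times\Y\to\R$ be smooth and $\bar\eta(x)=\eta(x,T(x))$. Then
\[
\sqrt n\Big(\int\eta\,d\widehat\pi_n-P\bar\eta\Big)\xrightarrow{w}N\big(0,\,\Var_P(a_{\eta,0})+\Var_P(\bar\eta-a_{\eta,0})\big).
\]
\end{theorem}

The estimators above use all $n^2$ entries of the cost matrix. This is not necessary.

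\begin{theorem}[Almost linear size]\label{th:fast}
Let $\beta\in(0,1)$. There are estimators of $\OT$ and $P\bar\eta$ with the limit laws of Theorems~\ref{th:cost} and~\ref{th:plan} that are linear combinations of QOT solutions on subsamples. The cost matrices of these subproblems have $O(n^{1+\beta}\log n)$ entries in total. The same solutions yield consistent estimators of the limiting variances.
\end{theorem}

Each subproblem is a flow problem with separable convex costs, a class for which almost linear time algorithms are available \cite{Chen}.

\begin{remark}
The estimators depend on $d$, but not on $\X$, $\Y$ or any coordinates on them. The exponent in \eqref{eq:tuning} is not optimized, we have not tracked how many derivatives are used, and the constants depend on the problem and on $M$. Whether Theorem~\ref{th:exp} holds for $U=0$ in the presence of a boundary is left open.
\end{remark}

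\subsection{Proof methodology}

In the proofs we identify $\Y$ with $\X$ through $T$, so that $Q=P$. We write $f=f_0+\ell^2F$ and $g=g_0+\ell^2G$, and set
\[
k(s)=\EE(s-U)_+,\qquad \xi(x,y)=F(x)+G(y)-D(x,y)/\ell^2 .
\]
The density of the coupling is then $\ell^{-d}k(\xi)$, and its marginal densities are
\begin{equation}\label{eq:marg}
\cN_1(x)=\ell^{-d}\int k(\xi(x,y))\,dP(y),\qquad \cN_2(x)=\ell^{-d}\int k(\xi(y,x))\,dP(y).
\end{equation}
The argument has three steps.
\begin{enumerate}
\item[(i)] We solve $\cN_1=\cN_2=1$, and also the linearized system, up to $O(\ell^N)$ for any $N$ (Proposition~\ref{pr:approx}). After rescaling, the system has a triangular limit as $\ell\to0$. Its diagonal blocks are a multiplication operator, $L$, and two operators on the half-line (Proposition~\ref{pr:half}).
\item[(ii)] We show that approximate solutions are close to exact ones, at the loss of a fixed power of $\ell$ (Lemma~\ref{le:stab}). The same lemma covers the population and the sample.
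\item[(iii)] We linearize the empirical problem as in \cite{source}, but around the approximate solution (Proposition~\ref{pr:lin}).
\end{enumerate}
The losses in (ii) and (iii) are harmless because (i) holds to all orders, which allows $\ell$ to be a very small negative power of $n$.

\section{Boundary layer estimates}\label{se:layer}

Define $\bar k(s)=\int_{\R^{d-1}}k(s-|z|^2/2)\,dz$, with $\bar k=k$ if $d=1$. Both functions are convex, vanish on $(-\infty,0]$ and increase strictly to infinity on $[0,\infty)$. In case (a) they are smooth. For a number $\rho>0$, let $s_\rho>0$ be the solution of
\[
\rho\int_{\R^d}k(2s_\rho-|z|^2/2)\,dz=1 .
\]
It is a smooth function of $\rho$.

\subsection{The half-line problem}

This subsection concerns case (a). Call a symmetric measurable kernel $w$ on an interval \emph{admissible} if
\[
c\,\1_{\{|t-s|\le c\}}\le w(t,s)\le C\,\1_{\{|t-s|\le C\}}
\]
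for some $0<c<1<C$. Put
\[
\G_\pm h(t)=\int w(t,s)\big(h(t)\pm h(s)\big)\,ds,\qquad
e_\pm(h;I)=\iint_{I\times I}w(t,s)\big(h(t)\pm h(s)\big)^2 .
\]
Let $h_I$ be the mean of $h$ on $I$. On an interval of length $c$, expanding the square gives $\iint(h(t)+h(s))^2\ge2c\int h^2$ and $\iint(h(t)-h(s))^2=2c\int(h-h_I)^2$. Covering by overlapping intervals, we obtain for $|I|\ge c$
\begin{equation}\label{eq:coer}
\int_Ih^2\lesssim e_+(h;I),\qquad \int_I(h-h_I)^2\lesssim e_-(h;I).
\end{equation}
The first constant does not depend on $I$, and the second depends only on an upper bound for $|I|$.

\begin{lemma}\label{le:linear}
Let $w$ be admissible on $[0,\infty)$. There is $\lambda_0=\lambda_0(c,C)>0$ with the following property. If $0<\lambda\le\lambda_0$ and $q=O(e^{-\lambda t})$, with $\int q=0$ in the case of $\G_-$, then $\G_\pm h=q$ has a unique solution $h=O(e^{-\lambda t})$. In the case of $\G_+$, it is the only solution in $L^2$.
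\end{lemma}

\begin{proof}
Let $E(R)=e_\pm(h;[R,\infty))$. By \eqref{eq:coer}, the functions of finite energy form a Hilbert space (modulo constants for $e_-$), on which $\zeta\mapsto\int q\zeta$ is bounded. Hence there is a unique $h$ in this space with
\[
\frac12\iint w(t,s)\big(h(t)\pm h(s)\big)\big(\zeta(t)\pm\zeta(s)\big)=\int q\zeta\quad\text{for all $\zeta$ of finite energy.}
\]
For $R\ge C$ let $I=[R-C,R+C]$ and take $\zeta=(h-\bar h)\1_{[R,\infty)}$, where $\bar h=0$ for $\G_+$ and $\bar h=h_I$ for $\G_-$. Pairs with $t,s\ge R$ contribute $E(R)/2$. The other relevant pairs lie in $I\times I$. By \eqref{eq:coer}, they contribute at most a multiple of $e_\pm(h;I)\le E(R-C)-E(R+C)$. Again by \eqref{eq:coer}, the right-hand side is at most $C_\lambda e^{-\lambda R}E(R-C)^{1/2}$. Thus
\[
E(R+C)\le C'\big(E(R-C)-E(R+C)\big)+\tfrac12E(R-C)+C_\lambda' e^{-2\lambda R},
\]
with $C'$ independent of $\lambda$. So $E(R+C)\le\vartheta E(R-C)+C_\lambda' e^{-2\lambda R}$ with $\vartheta=(C'+\frac12)/(C'+1)<1$.

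If $\vartheta e^{4C\lambda}<1$, iteration gives $E(R)=O(e^{-2\lambda R})$. By \eqref{eq:coer}, and after subtracting a constant in the case of $\G_-$, the $L^2$ norm of $h$ on $[t,t+1]$ is $O(e^{-\lambda t})$. The pointwise bound follows from
\begin{equation}\label{eq:point}
h(t)\int w(t,s)\,ds=q(t)\mp\int w(t,s)h(s)\,ds .
\end{equation}
Exponentially decaying functions have finite energy, which gives uniqueness.
\end{proof}

Let $\cE^m_\lambda$ be the Banach space of $u\in\mathcal C^m([0,\infty))$ such that $e^{\lambda t}u^{(j)}(t)$ is bounded for $j\le m$.

\begin{proposition}\label{pr:half}
Let $\rho$ range over a compact interval in $(0,\infty)$. For all small $\lambda>0$ and all $m$, the following hold.
\begin{enumerate}
\item[(i)] There is a unique $\varphi_\rho\in s_\rho+\cE^m_\lambda$ with
\begin{equation}\label{eq:half}
\rho\int_0^\infty\bar k\big(\varphi_\rho(t)+\varphi_\rho(s)-\tfrac12(t-s)^2\big)\,ds=1\quad\text{for all }t\ge0 .
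\end{equation}
Moreover, $\inf\varphi_\rho>0$.
\item[(ii)] For $w(t,s)=\rho\,\bar k'(\varphi_\rho(t)+\varphi_\rho(s)-\frac12(t-s)^2)$, the maps
\[
u\mapsto\G_+u\qquad\text{and}\qquad(u,b)\mapsto\G_-(u+bt)
\]
are isomorphisms from $\cE^m_\lambda$ and $\cE^m_\lambda\times\R$, respectively, onto $\cE^m_\lambda$.
\item[(iii)] The function $\varphi_\rho-s_\rho\in\cE^m_\lambda$ and the inverses of these maps depend smoothly on $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: bounded intervals.} Let $R\ge1$. For continuous $\varphi$ on $[0,R]$, define $\varphi^\star$ by
\[
\rho\int_0^R\bar k\big(\varphi^\star(t)+\varphi(s)-\tfrac12(t-s)^2\big)\,ds=1 .
\]
Differentiating shows that $(\varphi^\star)'(t)$ is a weighted average of $t-s$ over the $s$ where the integrand is positive. Thus $\varphi^\star$ is $R$-Lipschitz. The map $\varphi\mapsto\varphi^\star$ is $1$-Lipschitz in the uniform norm, and $(\varphi+a)^\star=\varphi^\star-a$. Schauder's theorem gives a fixed point modulo constants, and a shift gives $\varphi^\star=\varphi$.

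Let $B=\max\varphi$, attained at $t_0$. Clearly $B>0$ and $\varphi\ge-B$. The integrand vanishes for $|t-s|\ge2\sqrt B$, so $|\varphi'|\le2\sqrt B$. If $B\ge4$, then $\varphi\ge B/2$ on an interval of length $1/2$ containing $t_0$, and the equation at $t_0$ gives $\rho\,\bar k(B)\le2$. Hence $\varphi$ and $\varphi'$ are bounded uniformly in $R$.

\emph{Step 2: existence and decay.} The function $u=\varphi-s_\rho$ satisfies
\[
\G_+u(t)=1-\rho\int_0^R\bar k\big(2s_\rho-\tfrac12(t-s)^2\big)\,ds,
\]
where $\G_+$ is formed with the kernel $\rho\int_0^1\bar k'(2s_\rho-\frac12(t-s)^2+\theta u(t)+\theta u(s))\,d\theta$. This kernel is admissible uniformly in $R$, because $u$ is bounded and $s_\rho>0$. The right-hand side is bounded, and it vanishes outside a bounded neighborhood of $\{0,R\}$. Testing with $u$ and using \eqref{eq:coer} bounds $\|u\|_{L^2}$ uniformly in $R$.

Along a subsequence $R\to\infty$, we obtain a bounded Lipschitz solution $\varphi$ of \eqref{eq:half} with $u\in L^2$. It satisfies the last display with $R=\infty$, so $u=O(e^{-\lambda t})$ by Lemma~\ref{le:linear}. With $w$ as in (ii), the inequality $\bar k(a)\le a\bar k'(a)$ shows that $\int w(t,s)\,ds$ is bounded away from zero. By the implicit function theorem, $\varphi$ is smooth and
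\begin{equation}\label{eq:phiprime}
\varphi'(t)\int w(t,s)\,ds=\int w(t,s)(t-s)\,ds .
\end{equation}
For large $t$, the right-hand side would vanish if $u$ were zero. Differentiating \eqref{eq:phiprime} repeatedly therefore shows that all derivatives of $u$ are $O(e^{-\lambda t})$.

\emph{Step 3: positivity and uniqueness.} Write $\sigma(t,s)=\varphi(t)+\varphi(s)-\frac12(t-s)^2$. The function $t^2/2-\varphi(t)$ is convex, since its epigraph is the convex set
\[
\Big\{(t,v):\ \rho\int\bar k\big(ts-v-s^2/2+\varphi(s)\big)\,ds\le1\Big\}.
\]
Hence $\sigma(t,\cdot)$ is concave. Suppose that $\sigma(t,t)\le0$. Then $\{\sigma(t,\cdot)>0\}$ lies on one side of $t$, say the right, and contains some $t'$. The function $\sigma(t',\cdot)-\sigma(t,\cdot)$ is increasing and is positive at $t$. So the integral in \eqref{eq:half} is strictly larger at $t'$ than at $t$, a contradiction. Thus $\varphi>0$. As $\varphi\to s_\rho$, we have $\inf\varphi>0$, and $w$ is admissible.

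If $\tilde\varphi\in s_\rho+\cE^0_\lambda$ is another solution, testing the difference of the equations with $\varphi-\tilde\varphi$ gives $\iint(\bar k(\sigma)-\bar k(\tilde\sigma))(\sigma-\tilde\sigma)=0$. Hence $\sigma=\tilde\sigma$ wherever $\sigma>0$, in particular on the diagonal.

\emph{Step 4: proof of (ii) and (iii).} The kernel $w$ has bounded derivatives, so \eqref{eq:point} upgrades Lemma~\ref{le:linear} to $\cE^m_\lambda$. This proves the claim for $\G_+$. It also shows that $\G_-$ maps $\cE^m_\lambda$ bijectively onto the functions in $\cE^m_\lambda$ with integral zero. By \eqref{eq:phiprime}, $\G_-t\in\cE^m_\lambda$, and by symmetry of $w$,
\[
\int_0^\infty\G_-t\;dt=-\lim_{R\to\infty}\iint_{t<R<s}w(t,s)(s-t)<0 .
\]
This proves (ii).

The left-hand side of \eqref{eq:half} minus one is a smooth map of $(\rho,u)$ into $\cE^m_\lambda$, and its derivative in $u$ is $\G_+$. The implicit function theorem and uniqueness show that $\rho\mapsto\varphi_\rho-s_\rho$ is smooth. The case $m=0$ shows that the admissibility constants, and hence $\lambda$, can be chosen locally uniformly in $\rho$. Finally, the maps in (ii) depend smoothly on $\rho$ in operator norm, and so do their inverses.
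\end{proof}

\subsection{Expansion of the marginals}

We return to both cases of Assumption~\ref{as:U}. To treat the linearized system at the same time, we allow an extra term in $\xi$:
\begin{equation}\label{eq:xi}
\xi(x,y)=F(x)+G(y)-D(x,y)/\ell^2-\eta_0(x,y).
\end{equation}

\begin{lemma}\label{le:taylor}
Let $F,G$ be linear combinations of finitely many fixed smooth functions and terms $[u]_\ell$, $\ell[u]_\ell$. Let $\eta_0$ be a multiple of a fixed smooth function that vanishes on the diagonal. Let the vector $\theta$ of all coefficients range over a bounded set, and in case (b) suppose that $F+G$ is bounded below by a positive constant. If $\eta$ is smooth and $\Phi$ is $k$ or $s\mapsto\EE(s-U)_+^2$, then
\[
I(x)=\ell^{-d}\int\Phi(\xi(x,y))\,\eta(x,y)\,dP(y)
\]
has a two-scale expansion, which can be differentiated in $\theta$ any number of times. Its outer part contains only even powers of $\ell$. The same holds with $\xi(y,x)$ in place of $\xi(x,y)$.
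\end{lemma}

\begin{proof}
The integrand vanishes unless $\dist(x,y)\le C\ell$. In a chart put $y=x+\ell z$. Since $D$ vanishes to second order on the diagonal, $D(x,y)/\ell^2$ and $D(y,x)/\ell^2$ are smooth in $(x,z,\ell)$, and both equal $|z|^2/2$ at $\ell=0$.

Drop the layer terms, extend the data smoothly across the boundary, and integrate over a large ball of $z$. The result $I^o(x,\ell,\theta)$ is smooth, also for $\ell\le0$. In case (a) this is clear. In case (b), $\xi$ is a smooth perturbation of $F(x)+G(x)-|z|^2/2$. The boundary of $\{\xi>0\}$ is then a smooth graph in polar coordinates, depending smoothly on $(x,\ell,\theta)$, and the claim follows as well. The substitution $z\mapsto-z$ shows that $I^o$ is even in $\ell$. Away from the boundary, $I-I^o$ is smaller than any power of $\ell$. So the Taylor coefficients of $I^o$ do not depend on the chart or the extension, and they form the outer part.

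Near the boundary, put $x=(x',\ell t)$ and $y=(x'+\ell z',\ell s)$ with $s\ge0$. Then $I-I^o$ is a smooth function of $(x',t,\ell,\theta)$ as long as $\ell t$ is small. For $t\ge C$ the constraint $s\ge0$ is inactive, so $I-I^o$ is due to the layer terms alone. Hence all its derivatives decay exponentially in $t$, at a common rate. Taylor's formula in $\ell$ at fixed $t$ gives the layer part.
\end{proof}

\section{Proof of the complete expansion}\label{se:exp}

\subsection{Approximate solutions}

A \emph{profile} $V=(S^o,S^b,A^o,A^b)$ consists of smooth functions $S^o,A^o$ on $\X$ and layer functions $S^b,A^b$. It determines
\[
S=S^o+[S^b]_\ell,\qquad A=A^o+\ell[A^b]_\ell,\qquad F=S+A,\qquad G=S-A .
\]
In case (b) we only evaluate the marginals near profiles with $S^o>0$. With $\xi$ from \eqref{eq:xi} and $\cN_1,\cN_2$ from \eqref{eq:marg}, set
\[
\Sigma=\tfrac12(\cN_1+\cN_2)-1,\qquad \Theta=\tfrac12(\cN_1-\cN_2).
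\]
Both marginals have the same mass, so
\begin{equation}\label{eq:mass}
P\Theta=0 .
\end{equation}

At order $\ell^0$, both $\xi(x,y)$ and $\xi(y,x)$ reduce to $S(x)+S(y)-|z|^2/2$. Thus the expansion of $\Theta$ has no term of order zero. By Lemma~\ref{le:taylor}, its outer part starts at order $\ell^2$ and its layer part at order $\ell$. The \emph{reduced residual} is the following quadruple of formal power series in $\ell$: the outer part of $\Sigma$, the layer part of $\Sigma$, the outer part of $\Theta$ divided by $\ell^2$, and the layer part of $\Theta$ divided by $\ell$. Denote its constant term by $\cR(V)=(\Sigma^o,\Sigma^b,\Theta^o,\Theta^b)$.

\begin{lemma}\label{le:tri}
For $x'\in\partial\X$, let $\varphi(t)=S^o(x')+S^b(x',t)$, and form $\G_-$ with the kernel $\rho(x')\bar k'(\varphi(t)+\varphi(s)-\frac12(t-s)^2)$. Then
\begin{align}
\Sigma^o(x)&=\rho(x)\int_{\R^d}k\big(2S^o(x)-\tfrac12|z|^2\big)\,dz-1,\label{eq:R1}\\
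\Sigma^o(x')+\Sigma^b(x',t)&=\rho(x')\int_0^\infty\bar k\big(\varphi(t)+\varphi(s)-\tfrac12(t-s)^2\big)\,ds-1,\label{eq:R2}\\
\Theta^o&=-\frac1{2\rho}\operatorname{div}\big((1+\Sigma^o)\rho\nabla A^o\big)+\cdots,\label{eq:R3}\\
\Theta^b(x',\cdot)&=\G_-\big(A^b(x',\cdot)+t\,\partial_rA^o(x')\big)+\cdots,\label{eq:R4}
\end{align}
where the omitted terms do not depend on $A^o$ or $A^b$.
\end{lemma}

\begin{proof}
The first two formulas are the limits of $\Sigma$ at an interior point and at $(x',\ell t)$. The term $A$ changes $\xi(x,y)$ by $A(x)-A(y)$ and $\xi(y,x)$ by the opposite amount. In the boundary coordinates of the previous proof,
\[
A(x)-A(y)=\ell\big(A^b(x',t)-A^b(x',s)+(t-s)\partial_rA^o(x')-\langle\nabla A^o(x'),z'\rangle\big)+O(\ell^2).
\]
To first order in $\ell$, the resulting change of $\Theta$ is the integral of this expression against $\rho\,k'(\varphi(t)+\varphi(s)-\frac12(t-s)^2-\frac12|z'|^2)\,dz'ds$. The term that is odd in $z'$ drops out, which gives \eqref{eq:R4}.

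For \eqref{eq:R3}, let $\zeta$ be smooth and supported in the interior. Then
\[
2P(\zeta\Theta)=\ell^{-d}\iint k(\xi(x,y))\big(\zeta(x)-\zeta(y)\big)\,dP(x)\,dP(y).
\]
Integration by parts gives
\begin{equation}\label{eq:moment}
\rho\int k'\big(2S^o-\tfrac12|z|^2\big)z_iz_j\,dz=\delta_{ij}\,\rho\int k\big(2S^o-\tfrac12|z|^2\big)\,dz=\delta_{ij}(1+\Sigma^o).
\end{equation}
By dominated convergence, $A$ therefore changes $2P(\zeta\Theta)$ by $\ell^2\int(1+\Sigma^o)\langle\nabla A^o,\nabla\zeta\rangle\,dP+o(\ell^2)$.
\end{proof}

In the next statement, and from then on, $\xi$ is defined with $\eta_0=0$. In case (b), $k'=\1_{(0,\infty)}$.

\begin{proposition}\label{pr:approx}
There are profiles $V_0,V_1,\dots$ such that, for every $N\ge1$, the pair $(F,G)$ determined by $\sum_{j\le N}\ell^jV_j$ has the following properties for small $\ell$.
\begin{enumerate}
\item[(i)] $\cN_1=1+O(\ell^N)$ and $\cN_2=1+O(\ell^N)$.
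\item[(ii)] There are $\kappa,C>0$ such that $\xi\le C$ everywhere, $\xi\ge2\kappa$ if $\dist(x,y)\le\kappa\ell$, and $\xi\le-1$ if $\dist(x,y)\ge C\ell$.
\item[(iii)] Let $\eta,h$ be smooth with $Ph=0$. There are functions $a,b$, converging uniformly to $a_{\eta,h}$ and $\bar\eta-a_{\eta,h}$ as $\ell\to0$, such that $\eta^\circ=\eta-a\oplus b$ is $O(\ell)$ for $\dist(x,y)\le C\ell$ and
\begin{equation}\label{eq:adj}
\ell^{-d}\!\int k'(\xi)\eta^\circ\,dP(y)=-\ell^2h(x)+O(\ell^N),\qquad
\ell^{-d}\!\int k'(\xi)\eta^\circ\,dP(x)=O(\ell^N).
\end{equation}
\end{enumerate}
If $\partial\X=\emptyset$, then $V_j=0$ for odd $j$.
\end{proposition}

\begin{proof}
\emph{Step 1: the leading profile.} Take $S^o=s_{\rho(x)}$ and $S^b=\varphi_{\rho(x')}-s_{\rho(x')}$. By Proposition~\ref{pr:half}, $S^b$ is a layer function, and $\Sigma^o=\Sigma^b=0$. By \eqref{eq:R4} and Proposition~\ref{pr:half}(ii),(iii), the equation $\Theta^b=0$ determines a layer function $A^b$ and smooth Neumann data $\partial_rA^o$. By \eqref{eq:R3}, $\Theta^o=\frac12LA^o+\cdots$. Since $\X$ is connected, there is a smooth $A^o$ with these Neumann data for which $\Theta^o$ is a constant $c_0$. Then $P\Theta=c_0\ell^2+c_0'\ell^3+\cdots$, because the remaining layer terms of $\Theta$ are of order $\ell^2$ and live on a strip of width $\ell$. By \eqref{eq:mass}, $c_0=0$. This defines $V_0$ with $\cR(V_0)=0$.

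\emph{Step 2: higher orders.} By Lemma~\ref{le:tri}, the derivative $\cR'(V_0)$ is triangular. The first component is a positive multiple of $S^o$. Given $S^o$, the second acts on $S^b$ through $\G_+$. Given both, the last two are solved as in Step~1. Hence, for any quadruple $E$ of smooth and layer functions, there is a profile $W$ with
\begin{equation}\label{eq:solve}
\cR'(V_0)W=E+(0,0,c_0,0)\quad\text{for some constant }c_0 .
\end{equation}
Apply Lemma~\ref{le:taylor} to the profiles $V_0+\sum_j\theta_jV_j$ and then substitute $\theta_j=\ell^j$. This shows that the reduced residual of a polynomial $\sum_j\ell^jV_j$ is well defined, and that adding $\ell^jW$ with $j\ge1$ changes it by $\ell^j\cR'(V_0)W$ plus higher powers.

Suppose that $V_0,\dots,V_{j-1}$ leave a reduced residual $-\ell^jE+\cdots$, and choose $V_j=W$ from \eqref{eq:solve}. The new reduced residual is $\ell^j(0,0,c_0,0)+\cdots$. Then $P\Theta=c_0\ell^{j+2}+O(\ell^{j+3})$, and \eqref{eq:mass} gives $c_0=0$. Induction proves (i). Without boundary, the series for fixed $\theta$ contain only even powers, so we may take $V_j=0$ for odd $j$.

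Since $\inf\varphi_\rho>0$ and $s_\rho>0$, the function $S$ is bounded below by a positive constant for small $\ell$. As $A(x)-A(y)=O(\ell)$ for $\dist(x,y)\lesssim\ell$ and $D$ is comparable to $\dist^2$, (ii) follows.

\emph{Step 3: the linearized system.} By absorbing $\bar\eta(y)=\eta(y,y)$ into $b$, we may assume that $\eta$ vanishes on the diagonal. This does not change $v_\eta$. Let $(a,b)$ be the pair determined by $\sum_{j\le N}\ell^jW_j$, for profiles $W_j$ to be chosen. Replace $(F,G,\eta_0)$ by $(F+\tau a,G+\tau b,\tau\eta)$, and denote by a dot the derivative at $\tau=0$. Then \eqref{eq:adj} says that $\dot\Sigma-\ell^2h/2$ and $\dot\Theta-\ell^2h/2$ are $O(\ell^N)$.

By Lemma~\ref{le:taylor}, these two functions have a reduced residual. It is affine in the $W_j$, and $W_j$ enters first through $\ell^j\cR'(V_0)W_j$. Moreover $P(\dot\Theta-\ell^2h/2)=0$. So the induction of Step~2, now started at $j=0$, gives \eqref{eq:adj}.

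Neither $\eta$ nor $h$ enters the first two components at order zero. Thus $W_0=(0,0,a_0,\ast)$ for a smooth function $a_0$. It follows that $a=a_0+O(\ell)$, $b=-a_0+O(\ell)$, and $\eta^\circ=O(\ell)$ for $\dist(x,y)\le C\ell$.

To identify $a_0$, we may assume $N\ge3$. Test the two equations in \eqref{eq:adj} with a smooth $\zeta$ and subtract:
\[
\ell^{-d}\iint k'(\xi)\,\frac{-\eta^\circ(x,y)}{\ell}\,\frac{\zeta(x)-\zeta(y)}{\ell}\,dP(x)\,dP(y)=P(h\zeta)+O(\ell).
\]
For interior $x$ and $y=x+\ell z$, the two quotients converge to $2S_1^o(x)-\langle\nabla a_0-v_\eta,z\rangle$ and $-\langle\nabla\zeta,z\rangle$, where $S_1^o$ is the first component of $W_1$. The term with $S_1^o$ is odd in $z$. Dominated convergence and \eqref{eq:moment} give $\int\langle\nabla a_0-v_\eta,\nabla\zeta\rangle\,dP=P(h\zeta)$, which is \eqref{eq:LMA}.
\end{proof}

\subsection{Stability}

We treat population and sample together. Rows $i$ and columns $j$ range over probability spaces $(I,\mu)$ and $(J,\nu)$. Each row has a position $x_i\in\X$, and each pair carries a random variable $\xi_{ij}$.
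\begin{itemize}
\item In the population, $I=J=\X$, $\mu=\nu=P$ and $\xi_{xy}=\xi(x,y)-U$.
\item For a given sample, $\mu$ and $\nu$ are uniform on $\{1,\dots,n\}$, $x_i=X_i$, and $\xi_{ij}=\xi(X_i,Y_j)-U_{ij}$ is regarded as deterministic.
\end{itemize}
A \emph{row average} is $\int\EE[\,\cdot\,]\,d\nu(j)$, and a \emph{column average} is $\int\EE[\,\cdot\,]\,d\mu(i)$. Put $\sigma_{ij}=\PP(\xi_{ij}>\kappa)$. Fix a cover of $\X$ by $O(\ell^{-d})$ balls of radius $\kappa\ell/8$.

\begin{lemma}\label{le:stab}
Let $\delta_0>0$ and $\delta=\ell^{-5d-1}\delta_0\le\ell^{6d+1}$. Assume the following.
\begin{enumerate}
\item[(S1)] All row and column averages of $\ell^{-d}(\xi_{ij})_+$ are $1+O(\delta_0)$.
\item[(S2)] All row and column averages of $\1_{\{|\xi_{ij}|\le2\delta\}}$ are $O(\delta)$.
\item[(S3)] The rows located in any ball of the cover have $\mu$-measure $\gtrsim\ell^d$. If $\dist(x_i,x_{i'})\le\kappa\ell/2$, then $\int\min(\sigma_{ij},\sigma_{i'j})\,d\nu(j)\gtrsim\ell^d$. For every $j$, $\int\sigma_{ij}\,d\mu(i)\gtrsim\ell^d$.
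\end{enumerate}
Then, for small $\ell$, there are $\alpha,\beta$ with $|\alpha_i|,|\beta_j|\le\delta$ such that all row and column averages of $\ell^{-d}(\xi_{ij}+\alpha_i+\beta_j)_+$ equal one. Any other pair with these averages is of the form $(\alpha+t,\beta-t)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Poincar\'e inequality.} For given $\alpha,\beta$, let
\[
e_i=\ell^{-d}\int\sigma_{ij}(\alpha_i+\beta_j)^2\,d\nu(j),\qquad e=\int e_i\,d\mu(i).
\]
Suppose $\dist(x_i,x_{i'})\le\kappa\ell/2$. Integrating $(\alpha_i-\alpha_{i'})^2\le2(\alpha_i+\beta_j)^2+2(\alpha_{i'}+\beta_j)^2$ against $\min(\sigma_{ij},\sigma_{i'j})\,d\nu(j)$ gives $(\alpha_i-\alpha_{i'})^2\lesssim e_i+e_{i'}$. Each ball of the cover contains a row with $e_i\lesssim\ell^{-d}e$, and any two balls are joined by a chain of $O(\ell^{-d})$ intersecting balls. After a shift $(\alpha+t,\beta-t)$, we thus have $|\alpha_i|\lesssim\sqrt{e_i}+\ell^{-3d/2}\sqrt e$ for all $i$.

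Integrating $\beta_j^2\le2(\alpha_i+\beta_j)^2+2\alpha_i^2$ against $\sigma_{ij}$ gives $\|\beta\|_2^2\lesssim e+\ell^{-d}\|\alpha\|_2^2$. Altogether,
\begin{equation}\label{eq:poinc}
\|\alpha\|_2^2+\|\beta\|_2^2\lesssim\ell^{-4d}e .
\end{equation}

\emph{Step 2: the linear problem.} Let $w_{ij}=\ell^{-d}\PP(\xi_{ij}>0)\ge\ell^{-d}\sigma_{ij}$. Let $\mathbb L(\alpha,\beta)$ be the pair of row and column averages of $w_{ij}(\alpha_i+\beta_j)$. If $p,q$ are bounded and $\int p\,d\mu=\int q\,d\nu$, then \eqref{eq:poinc} and the Lax--Milgram lemma give a solution of $\mathbb L(\alpha,\beta)=(p,q)$, unique up to shifts, with $L^2$ norm $\lesssim\ell^{-4d}\|(p,q)\|_\infty$. We have
\[
\alpha_i\int w_{ij}\,d\nu(j)=p_i-\int w_{ij}\beta_j\,d\nu(j),
\]
where $\int w_{ij}\,d\nu(j)\gtrsim1$ and $w_{ij}\le\ell^{-d}$, and similarly for $\beta_j$. Hence $\mathbb L^{-1}$ has norm $\lesssim\ell^{-5d}$ for the uniform norm modulo shifts.

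\emph{Step 3: contraction.} For $\Delta=(\alpha,\beta)$, write the row and column averages in the statement as $1+r+\mathbb L\Delta+H(\Delta)$, where $r=O(\delta_0)$ is their error at $\Delta=0$. The row and column parts of $r$ have equal integrals, and so do those of $H(\Delta)$. The function
\begin{equation}\label{eq:kink}
s\mapsto(\xi_{ij}+s)_+-(\xi_{ij})_+-s\1_{\{\xi_{ij}>0\}}
\end{equation}
is $1$-Lipschitz, vanishes at $0$, and vanishes on $[-2\delta,2\delta]$ unless $|\xi_{ij}|\le2\delta$. By (S2), $H$ is therefore $O(\ell^{-d}\delta)$-Lipschitz on the ball of radius $\delta$. So $\Delta\mapsto-\mathbb L^{-1}(r+H(\Delta))$ is $O(\ell)$-Lipschitz there and sends $0$ to a point of norm $O(\ell\delta)$. It has a fixed point in that ball.

Any other solution defines the same optimal density \eqref{eq:density}. This density is positive where $\xi_{ij}>\kappa$, so the difference of the two solutions has $e=0$. By \eqref{eq:poinc} it is a shift almost everywhere, and then everywhere, because each constraint determines $\alpha_i$ from $\beta$ or $\beta_j$ from $\alpha$.
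\end{proof}

\subsection{End of the proof of Theorem~\ref{th:exp}}

Let $N\ge11d+2$, take $(F,G)$ from Proposition~\ref{pr:approx}, and apply Lemma~\ref{le:stab} to the population with $\delta_0=\ell^N$. Condition (S1) is Proposition~\ref{pr:approx}(i). Condition (S2) holds in case (a) because $U$ has a bounded density. In case (b) it holds because the gradient of $z\mapsto\xi(x,x+\ell z)$ is bounded away from zero where $\xi$ is near zero, and likewise in the other variable. Condition (S3) follows from Proposition~\ref{pr:approx}(ii) and $\PP(U<\kappa)>0$.

Hence potentials exist, are unique up to shifts, and equal $(f_0+\ell^2F,\,g_0+\ell^2G)$ up to a shift and $O(\ell^{N-5d})$. The shift that gives the stated normalization is $\frac{\ell^2}2P(F-G)$, which has an expansion. By \eqref{eq:density} and \eqref{eq:dual}, $\QOT_\ell$ and $\int\eta\,d\pi_\ell$ differ by $O(\ell^{N-6d-1})$ from
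\begin{equation}\label{eq:means}
\OT+\ell^2\Big(PF+PG-\frac{\ell^{-d}}2\iint\EE(\xi-U)_+^2\,dP\,dP\Big)\quad\text{and}\quad\ell^{-d}\iint\eta\,k(\xi)\,dP\,dP,
\end{equation}
respectively. By Lemma~\ref{le:taylor}, these have expansions in powers of $\ell$, with only even powers if $\partial\X=\emptyset$. The second one equals $P(\bar\eta\,\cN_1)+O(\ell)$, so its leading term is $P\bar\eta$. As $N$ is arbitrary, the theorem follows. \qed

\section{Proofs of the central limit theorems}\label{se:clt}

Let $Z_{n,\ell}$ be one of the two statistics
\[
\QOT_{n,\ell}\qquad\text{or}\qquad\int\eta\,d\pi_{n,\ell}+\int(h-P_nh)(f_{n,\ell}-f_0)\,dP_n .
\]
Let $(z_0,a_*,b_*)$ be $(\OT,f_0,g_0)$ in the first case and $(P\bar\eta,\,a_{\eta,h},\,\bar\eta-a_{\eta,h})$ in the second.

\begin{proposition}\label{pr:lin}
Fix $N\ge36d$. There are deterministic $z(\ell),a_\ell,b_\ell$, not depending on $n$, such that for small $\ell$ and $\ell^{-36d}\le n\le\ell^{-N}$,
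\[
Z_{n,\ell}=z(\ell)+(P_n-P)a_\ell+(Q_n-Q)b_\ell+R_{n,\ell},\qquad \|R_{n,\ell}\|_{L^2(\PP)}\lesssim\frac{\ell^{-17d}}n .
\]
Here $z(\ell)$ has an expansion in powers of $\ell$ with constant term $z_0$, and $(a_\ell,b_\ell)\to(a_*,b_*)$ uniformly.
\end{proposition}

\begin{proof}
\emph{Step 1: the good event.} Take $F,G,a,b,\eta^\circ$ from Proposition~\ref{pr:approx}, and set
\[
\delta_0=\ell^{-d-1}n^{-1/2},\qquad\delta=\ell^{-6d-2}n^{-1/2}.
\]
Then $\ell^N\le1/n\le\delta_0$ and $\delta\le\ell^{6d+1}$. Write $\eta^\circ_{ij}=\eta^\circ(X_i,Y_j)$ and $w_{ij}=\ell^{-d}\1_{\{\xi_{ij}>0\}}$. Consider the event on which (S1)--(S3) hold for the sample, $|P_nh|+|(P_n-P)F|\lesssim\delta_0$, and
\begin{equation}\label{eq:adjn}
\frac1n\sum_jw_{ij}\eta^\circ_{ij}=-\ell^2h(X_i)+O(\delta_0),\qquad\frac1n\sum_iw_{ij}\eta^\circ_{ij}=O(\delta_0)\qquad\text{for all }i,j .
\end{equation}
These are $O(n^2)$ conditions. Given at most two sample points, each concerns an average of $n$ independent terms, whose mean has the required property by Proposition~\ref{pr:approx} and the verification of (S1)--(S3) for the population. In each case the permitted deviation is at least a constant times $\ell^{-1}n^{-1/2}$ times the size of the terms. By Hoeffding's inequality, the event fails with probability $\lesssim n^2e^{-c/\ell^2}\lesssim n^{-2}$.

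The statistics $Z_{n,\ell}$ are bounded by a constant. For the potentials, this holds because the row constraints bound the oscillation of $f_{n,\ell}$ by $2\|c\|_\infty+\ell^2$. The terms $z(\ell),a_\ell,b_\ell$ found below are bounded as well, so the bad event contributes $O(1/n)$ to $\|R_{n,\ell}\|_{L^2}$. On the good event, Lemma~\ref{le:stab} shows that up to a shift
\[
f_{n,\ell}(X_i)=f_0(X_i)+\ell^2\big(F(X_i)+\alpha_i\big),\qquad g_{n,\ell}(Y_j)=g_0(Y_j)+\ell^2\big(G(Y_j)+\beta_j\big),
\]
with $|\alpha_i|,|\beta_j|\le\delta$.

\emph{Step 2: the cost.} The dual objective is concave in $(\alpha,\beta)$, and by (S1) its gradient at zero is $O(\delta_0)$. Hence
\begin{equation}\label{eq:costn}
\QOT_{n,\ell}=P_n(f_0+\ell^2F)+Q_n(g_0+\ell^2G)-\frac{\ell^{2-d}}{2n^2}\sum_{i,j}(\xi_{ij})_+^2+O(\delta\delta_0).
\end{equation}

\emph{Step 3: couplings and potentials.} The marginal constraints give
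\[
\int\eta\,d\pi_{n,\ell}=P_na+Q_nb+\frac{\ell^{-d}}{n^2}\sum_{i,j}\eta^\circ_{ij}(\xi_{ij}+\alpha_i+\beta_j)_+ .
\]
By (S2) and the properties of \eqref{eq:kink}, we may linearize the last sum in $\alpha_i+\beta_j$ with error $O(\ell^{-d}\delta^2)$. By \eqref{eq:adjn}, the linear term is
\[
\frac1{n^2}\sum_{i,j}w_{ij}\eta^\circ_{ij}(\alpha_i+\beta_j)=-\frac{\ell^2}n\sum_ih(X_i)\alpha_i+O(\delta\delta_0).
\]
On the other hand,
\[
\int(h-P_nh)(f_{n,\ell}-f_0)\,dP_n=\ell^2P_n\big(h(F-PF)\big)+\frac{\ell^2}n\sum_ih(X_i)\alpha_i+O(\delta\delta_0).
\]
The terms containing $\alpha$ cancel, and we are left with
\begin{equation}\label{eq:plann}
Z_{n,\ell}=P_n\big(a+\ell^2h(F-PF)\big)+Q_nb+\frac{\ell^{-d}}{n^2}\sum_{i,j}\eta^\circ_{ij}(\xi_{ij})_++O(\ell^{-d}\delta^2).
\end{equation}

\emph{Step 4: projections.} The error terms in \eqref{eq:costn} and \eqref{eq:plann} are $O(\ell^{-13d-4}/n)=O(\ell^{-17d}/n)$. Each double sum is an average $n^{-2}\sum\Psi(X_i,Y_j,U_{ij})$ with $|\Psi|\lesssim\ell^{-d}$. After subtracting its mean and its projections on $X_i$ and on $Y_j$, the summands are orthogonal, so what remains has $L^2$ norm $O(\ell^{-d}/n)$. By Proposition~\ref{pr:approx}(ii),(iii), the projections are uniformly $O(\ell^2)$ in \eqref{eq:costn} and $O(\ell)$ in \eqref{eq:plann}. This defines $a_\ell,b_\ell$ and proves their convergence.

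The mean of the main terms of \eqref{eq:costn} is the first expression in \eqref{eq:means}. By Proposition~\ref{pr:approx}(i), the mean of the main terms of \eqref{eq:plann} is the second expression plus $\ell^2P(hF)$, up to $O(\ell^N)=O(1/n)$. We take these as $z(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:pot}--\ref{th:plan}]
Choose $N>1/\gamma$ and apply Proposition~\ref{pr:lin} at $\ell,2\ell,\dots,M\ell$, where $\ell=n^{-\gamma}$. By \eqref{eq:tuning}, the remainders are $O(n^{17/36-1})=o(n^{-1/2})$ in $L^2$. The extrapolation of $z(\cdot)$ is $z_0+O(\ell^M)=z_0+o(n^{-1/2})$. The weights in \eqref{eq:rich} sum to one, so the extrapolations of $a_\ell$ and $b_\ell$ converge uniformly to $a_*$ and $b_*$. Therefore
\[
\widehat Z_n=z_0+(P_n-P)a_*+(Q_n-Q)b_*+o_{L^2}(n^{-1/2}).
\]
The three limit laws follow, taking $\eta=0$ for the potentials and $h=0$ for the couplings.

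It remains to prove the uniform bounds. On the good event, $f_{n,\ell}-f_0=\ell^2F+O(\delta)$ up to a constant. Denote by $\iota$ the composition of $T$ with the embedding of $\Y$. A further application of Hoeffding's inequality gives, with probability tending to one and for all $i$,
\[
T_{n,\ell}(X_i)=\ell^{-d}\int k(\xi(X_i,y))\,\iota(y)\,dP(y)+O(\ell^{-d}\delta).
\]
By Lemma~\ref{le:taylor}, the integral has a two-scale expansion whose leading outer term is $\iota$. On $\mathcal K$, all layer terms are smaller than any power of $\ell$. Extrapolation thus leaves errors $O(\ell^M+\ell^{-d}\delta)=O(n^{-1/2+9d\gamma})$.
\end{proof}

The last proof combines Proposition~\ref{pr:lin} with the antithetic multilevel Monte Carlo method; see \cite{Giles}.

\begin{proof}[Proof of Theorem~\ref{th:fast}]
Let $\gamma=\beta/(36d)$, $\ell=n^{-\gamma}$, $M>1/(2\gamma)$ and $N>1/\gamma$. For a set $B\subset\{1,\dots,n\}$, let $\widehat Z(B)$ be the extrapolation \eqref{eq:rich}, with this $\ell$, of the statistic computed from $(X_i,Y_i)_{i\in B}$. If $|B|\ge n^\beta$, Proposition~\ref{pr:lin} gives
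\begin{equation}\label{eq:batch}
\widehat Z(B)=\hat z+\frac1{|B|}\sum_{i\in B}\psi_i+R(B),\qquad\|R(B)\|_{L^2}\lesssim\frac{n^{17\beta/36}}{|B|}.
\end{equation}
Here $\hat z=z_0+o(n^{-1/2})$. The $\psi_i$ are centered, independent, uniformly bounded and do not depend on $B$. They converge uniformly to the centered version of $a_*(X_i)+b_*(Y_i)$.

Put $s_j=2^j\lceil n^\beta\rceil$, and let $J$ be the first index with $s_J^2\ge ns_0$. Put $q_0=\lfloor n/s_0\rfloor$ and $q_j=\lceil ns_0/s_j^2\rceil$ for $1\le j\le J$. For large $n$ we have $q_js_j\le n$, so we can choose $q_j$ disjoint sets $B_{j1},\dots,B_{jq_j}$ of size $s_j$. For $j\ge1$, split each into halves $B'_{ji},B''_{ji}$. Define
\[
\widetilde Z=\frac1{q_0}\sum_{i=1}^{q_0}\widehat Z(B_{0i})+\sum_{j=1}^J\frac1{q_j}\sum_{i=1}^{q_j}\Big(\widehat Z(B_{ji})-\frac{\widehat Z(B'_{ji})+\widehat Z(B''_{ji})}2\Big).
\]
The number of matrix entries used is $\lesssim\sum_jq_js_j^2\lesssim n^{1+\beta}\log n$.

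Insert \eqref{eq:batch}. For $j\ge1$ the constant and linear terms cancel. So $\widetilde Z$ is the sum of $\hat z$, the average of $q_0s_0=n(1-o(1))$ of the $\psi_i$, and a remainder. The mean of the remainder telescopes to $\EE R(B_{J1})$. By independence within each level, its standard deviation is $\lesssim\sum_jn^{17\beta/36}/(s_j\sqrt{q_j})$. Both are
\[
\lesssim\frac{n^{17\beta/36}\log n}{\sqrt{ns_0}}=o(n^{-1/2}).
\]
Hence $\widetilde Z$ has the same limit law as $\widehat Z_n$.

Finally, $\sqrt{s_0}\,R(B_{0i})\to0$ in $L^2$, and the normalized linear terms in \eqref{eq:batch} have bounded fourth moments. Since $q_0\to\infty$, the sample variance of $\sqrt{s_0}\,\widehat Z(B_{0i})$, $i\le q_0$, converges in probability to the limiting variance.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BLP} A.~Bensoussan, J.-L. Lions, and G.~C. Papanicolaou. Boundary layers and homogenization of transport processes. \emph{Publ. Res. Inst. Math. Sci.}, 15:53--157, 1979.

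\bibitem{Berthet} Q.~Berthet, M.~Blondel, O.~Teboul, M.~Cuturi, J.-P. Vert, and F.~Bach. Learning with differentiable perturbed optimizers. In \emph{NeurIPS}, 2020.

\bibitem{Caffarelli} L.~A. Caffarelli. Boundary regularity of maps with convex potentials II. \emph{Ann. of Math.}, 144:453--496, 1996.

\bibitem{CGN} C.~Cardoso-Perell\'o, A.~Gonz\'alez-Sanz, and M.~Nutz. Sharp asymptotics for regularized optimal transport. arXiv:2607.18191, 2026.

\bibitem{Chen} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

\bibitem{Chizat} L.~Chizat, P.~Roussillon, F.~L\'eger, F.-X. Vialard, and G.~Peyr\'e. Faster Wasserstein distance estimation with the Sinkhorn divergence. In \emph{NeurIPS}, 2020.

\bibitem{CT} G.~Conforti and L.~Tamanini. A formula for the time derivative of the entropic cost and applications. \emph{J. Funct. Anal.}, 280:108964, 2021.

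\bibitem{Cordero} D.~Cordero-Erausquin. Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I}, 329:199--202, 1999.

\bibitem{survey} E.~del Barrio, A.~Gonz\'alez-Sanz, J.-M. Loubes, and D.~Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. arXiv:2505.19104, 2025.

\bibitem{dBL} E.~del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.}, 47:926--951, 2019.

\bibitem{GGM} A.~Garriz-Molina, A.~Gonz\'alez-Sanz, and G.~Mordant. Infinitesimal behavior of quadratically regularized optimal transport and its relation with the porous medium equation. arXiv:2407.21528, 2024.

\bibitem{Giles} M.~B. Giles. Multilevel Monte Carlo methods. \emph{Acta Numer.}, 24:259--328, 2015.

\bibitem{source} A.~Gonz\'alez-Sanz, E.~del Barrio, and M.~Nutz. Sample complexity of quadratically regularized optimal transport. arXiv:2511.09807, 2025.

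\bibitem{GMS} A.~Gonz\'alez-Sanz, G.~Mordant, and S.~Sheng. Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649, 2026.

\bibitem{GN1} A.~Gonz\'alez-Sanz and M.~Nutz. Geometry and convergence of quadratically regularized optimal transport I. arXiv:2609.20400, 2026.

\bibitem{GN2} A.~Gonz\'alez-Sanz and M.~Nutz. Geometry and convergence of quadratically regularized optimal transport II. arXiv:2610.02077, 2026.

\bibitem{GNS} A.~Gonz\'alez-Sanz, M.~Nutz, and A.~J. Stromme. Finite-sample bounds for regularized optimal transport. arXiv:2606.25947, 2026.

\bibitem{HR} J.-C. H\"utter and P.~Rigollet. Minimax estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 49:1166--1194, 2021.

\bibitem{Kono} H.~Kono. Central limit theorems for optimal transport functionals. arXiv:2610.27857, 2026.

\bibitem{Loeper} G.~Loeper. Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna. \emph{Arch. Ration. Mech. Anal.}, 199:269--289, 2011.

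\bibitem{MBNW} T.~Manole, S.~Balakrishnan, J.~Niles-Weed, and L.~Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 52:966--998, 2024.

\bibitem{MNW} T.~Manole and J.~Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.}, 34:1108--1135, 2024.

\bibitem{Urbas} J.~Urbas. On the second boundary value problem for equations of Monge--Amp\`ere type. \emph{J. Reine Angew. Math.}, 487:115--124, 1997.

\bibitem{Vacher} A.~Vacher, B.~Muzellec, A.~Rudi, F.~Bach, and F.-X. Vialard. A dimension-free computational upper-bound for smooth optimal transport estimation. In \emph{COLT}, 2021.

\end{thebibliography}
\end{document}
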